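\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\DE}{\mathrm{DE}_G}
\newcommand{\OR}{\mathrm{OR}}
\newcommand{\rt}{u_{\mathrm{root}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ket}[1]{\lvert #1\rangle}

\title{Lower bound for quantum algorithms with few qubits\\ and unlimited classical memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hao, Huang and Liu \cite{HHL} ask for a way of proving time-space lower bounds in the quantum query
model that distinguishes qubits from classical bits. Their own bound, for a problem with short output,
charges for both kinds of memory and shows a polynomial loss in the number of queries.
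We give such a method, and obtain an exponential loss. For every $S$ from logarithmic up to a fixed
power of the input length $n$, we exhibit a decision problem that can be solved with $O(S)$ qubits and
$O(S\log^2 n)$ queries, but needs $n^{\Omega(1)}$ queries with $S$ qubits, even if classical memory is
unlimited. We also exhibit a total function whose Grover speedup is available with $O(S)$ qubits and
not with $S$. The proof carries the bottleneck argument of \cite{Wehr}, for thrifty branching programs
solving Dag Evaluation, over to superpositions of computation paths.
\end{abstract}

\tableofcontents

\section{How to read this paper}
Section \ref{s:intro} states the result informally, and Section \ref{s:defs} has all the definitions.
Section \ref{s:outline} explains how the pieces of the proof fit together and is the best place to start
on it. The central argument is in Section \ref{s:root}. Someone who wants only the exponential
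separation may omit Section \ref{s:search}. No proof depends on Section \ref{s:remarks}, which compares
the result with earlier work and says where the ingredients come from.

\section{Introduction}\label{s:intro}

A {\bf hybrid algorithm} (Definition \ref{d:hybrid}) is a quantum query algorithm with a bounded number
of qubits and an unbounded classical memory. Between two queries it may apply any operation or
measurement to its qubits, chosen as a function of everything it has measured so far. In particular it
may read its classical memory in superposition.

Suppose the input consists of $2^{\Theta(w)}$ variables of $w$ bits each, so that $O(w)$ qubits are
enough to make any query. Are further qubits ever needed, when classical memory is free? The usual
proofs of time-space lower bounds guess the whole contents of the memory at some moment, so they say
nothing here. We show that further qubits are needed at every scale. Our main result is
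Corollary \ref{c:main}(a) in Section \ref{s:sep}:
\begin{quote}
For all large $w$ and all $S$ with $w\le S\le 2^{w/100}$, there is a decision problem with
$2^{\Theta(w)}$ variables that is solved by a hybrid algorithm with $O(S)$ qubits and $O(Sw^2)$ queries,
while every hybrid algorithm with $S$ qubits needs $\Omega(2^{w/800})$ queries.
\end{quote}
The gap is exponential when $S$ is polynomial in $w$. The lower bound is optimal up to the constant in
the exponent, since $2^{O(w)}$ queries reveal the whole input. The same method gives a nearly quadratic
gap for a total function, and a superpolynomial gap relative to a uniformly random oracle.

\section{Preliminaries / Outline}

\subsection{Definitions}\label{s:defs}
Logarithms are to base 2. We write $W=\{0,1\}^w$, and $0,1$ also denote two fixed elements of $W$.

\begin{defn}[Dag Evaluation, thrifty variable \cite{Wehr}]
Let $G$ be a dag with node set $V$ and a single node $\rt$ of out-degree 0. The {\bf children} of $u$
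are the nodes with an arc into $u$, and $u$ is their {\bf parent}. A {\bf leaf} has no children.
An {\bf instance} $I$ of $\DE$ gives a value in $W$ to a variable $l_u$ for each leaf $u$, and to a
variable $f_u(\vec a)$ for each node $u$ with $d\ge1$ children and each $\vec a\in W^d$.
The {\bf thrifty variable} of a node $u$ and the {\bf value} $u^I$ are defined together by induction.
The thrifty variable is $l_u$ if $u$ is a leaf, and $f_u(v_1^I,\ldots,v_d^I)$ if $u$ has children
$v_1,\ldots,v_d$. The value $u^I$ is what $I$ gives to that variable.
\end{defn}

\begin{defn}[$\Phi\circ\DE$, query operator]
Let $\Phi$ be a problem with inputs $z\in W^m$. It may be a total function, a partial function or a
relation. An input to $\Phi\circ\DE$ is a list $I_1,\ldots,I_m$ of instances of $\DE$, and the task is
to solve $\Phi$ on the list of their root values. An {\bf address} is a pair $(i,x)$ where $i\in[m]$ and
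$x$ is a variable. The {\bf query operator} $O$ maps $\ket{i,x,b}$ to $\ket{i,x,b\oplus I_i(x)}$ for
$b\in W$, and acts trivially on strings that are not addresses.
\end{defn}

\begin{defn}[hybrid algorithm, transcript]\label{d:hybrid}
A hybrid algorithm with $s$ qubits and $T\ge1$ queries acts on a space of dimension $2^s$ that includes
the query register. For each sequence $c$ of at most $T$ earlier outcomes, it has finitely many possible
next outcomes $o$, with operators $K_{co}$ that do not depend on the input and satisfy
$\sum_o K_{co}^\dagger K_{co}=1$. Sequences of outcomes are called {\bf transcripts}. Put
\[
\psi_{o}=K_o\ket{0},\qquad \psi_{co}=K_{co}\,O\,\psi_c\quad(1\le|c|\le T),\qquad P(c)=\norm{\psi_c}^2 .
\]
So $P(c)$ is the probability of $c$, and for $|c|=t\le T$ the vector $\psi_c$ is the unnormalized state
just before query $t$. The output is a function of the {\bf full} transcript, which has length $T+1$.
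The algorithm {\bf solves} a problem if it is correct with probability at least $2/3$ on every
legal input.\footnote{One operator per outcome is no restriction: write the index of the Kraus operator
into the free classical memory. The model therefore covers randomness, resets, classical queries, and
any number of scratch qubits that live only between two consecutive queries.}
\end{defn}

\begin{defn}[the dag $G_{R,w}$]
Let $R\ge2$ be a power of 2 and let $N=2000R$. Give each element of $[N]$ between one and five
neighbours in $[N]$, so that every set of $r\le R$ elements has at least $3r$
neighbours.\footnote{Choose five neighbours of each element independently and uniformly. The
probability of failure is at most
$\sum_{r=1}^{R}\binom Nr\binom N{3r}(3r/N)^{5r}\le\sum_{r=1}^R(9e^4r/N)^r\le\sum_{r\ge1}4^{-r}<1$.}
Take layers $0,1,\ldots,w$, each a copy of $[N]$. The children of a node in layer $j<w$ are its
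neighbours in layer $j+1$. Choose $\rt$ in layer 0, and delete the nodes with no path to it.
\end{defn}

\begin{defn}[hard inputs]\label{d:hard}
For each $i\in[m]$ independently, let $\omega_i$ consist of a uniformly random instance $J_i$ and
independent uniform values $\ell_{i,u}\in W$ for the non-root nodes $u$. Given $z\in W^m$, put
$\ell_{i,\rt}=z_i$. Obtain $I_i$ from $J_i$ by writing $\ell_{i,u}$, for every $u$, into the variable
$l_u$ or $f_u(\ell_{i,v_1},\ldots,\ell_{i,v_d})$, where $v_1,\ldots,v_d$ are the children of $u$.
Then $u^{I_i}=\ell_{i,u}$. We call $(I_1,\ldots,I_m)$ the input {\bf given by} $z$ and
$\omega=(\omega_1,\ldots,\omega_m)$. Let $\Pi_i$ be the projector onto the address of the thrifty root
variable of $I_i$.
\end{defn}

Note that $\Pi_i$ does not depend on $z$, and that changing $z_i$ changes $O$ only on the range of
$\Pi_i$. If $z$ is uniformly random then so is the whole input.

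\begin{defn}[exposed instance]
Fix $z$ and a hybrid algorithm, so that $P(c)$ is a function of $\omega$. Let $Q_i(c)=\E_{\omega_i}P(c)$.
A transcript $c$ {\bf exposes} $i$ if $P(e)>4Q_i(e)$ for some prefix $e$ of $c$, possibly $c$ itself.
Let $X(c)$ be the set of $i$ that $c$ exposes. It depends on $z$ and $\omega$, and $X(c)\subseteq X(co)$.
\end{defn}

From now on $w$ is larger than some absolute constant, $G=G_{R,w}$, and
\begin{equation}\label{e:standing}
R\le2^{w/100},\qquad m\le2^{w/100},\qquad \beta=2^{-w/8}.
\end{equation}
We call a hybrid algorithm {\bf small} if it has $s\le Rw/2$ qubits and makes $T\le2^{w/100}$ queries.

\subsection{Outline of proof}\label{s:outline}
The starting point is the following theorem of Wehr \cite{Wehr}, in our notation.
\begin{quote}
If $G$ has black pebbling cost $p$, a deterministic branching program for $\DE$ that queries only
thrifty variables has at least $2^{wp}$ states.
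\end{quote}
His proof finds a moment on each computation path at which there are $p$ \emph{bottleneck nodes}. Each
of them has a parent that is queried before the node itself is queried again. A player who resumes the
computation from that moment can read their values off the names of the queried variables. So the state
must hold those values.

Two things go wrong for hybrid algorithms. First, there is no single computation path, and measuring
the path would destroy the interference. We instead write the state as a signed sum of a limited number
of terms, each having a definite bottleneck (Lemma \ref{l:bottleneck}). Second, the values may well be
stored, in the free classical memory. But then the transcript depends strongly on that instance. So we
compare the true distribution of transcripts with $Q_i$, which knows nothing about $\omega_i$. In that
comparison only the qubits have to be guessed (Lemma \ref{l:deduce}).

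The outcome is Theorem \ref{t:root}: a small algorithm almost never queries the thrifty root variable of
an unexposed instance. Theorem \ref{t:exposed} shows that $T$ queries expose only $O(T)$ instances on
average. Together they say that a small algorithm has, in effect, only classical access to the root
values. Theorem \ref{t:search} uses this for search, and Theorem \ref{t:sim} for an arbitrary $\Phi$.
Theorem \ref{t:upper} shows that $O(Rw)$ qubits restore full quantum access.

\subsection{Remarks on proofs by Hao, Huang, Liu and others}\label{s:remarks}
The method of Klauck, \v{S}palek and de Wolf \cite{KSW}, also used in \cite{HM}, gives quantum
time-space tradeoffs for problems with long outputs. Hao, Huang and Liu \cite{HHL} reach a short-output
problem, nested collision finding. In one setting of their parameters $O(N^{1/3})$ queries suffice,
while $S^{5/2}T=\Omega(N^{0.35})$ for $\Omega(\log N)\le S\le O(N^{1/45})$. As they report, Gao, Ji and
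Xie \cite{GJX} build on this to get a decision problem for which quantum algorithms with little space
need more queries than classical algorithms with much space. In these results $S$ counts classical bits
too. Section 1.2 of \cite{HHL} raises the problem of separating the two kinds of memory. It notes that
the known approaches concern streaming \cite{LRZ}, rest on conjectures, or are tailored to particular
constructions such as \cite{BHNZ}. For quantum \emph{depth} in place of the number of qubits,
separations with free classical help are known \cite{CCL,CM,ACC}. Blocki, Holman and Lee \cite{BHL}
study Grover search over functions defined by a dag, and point out the lack of lower bounds for general
algorithms. Theorem \ref{t:search} is such a bound for the number of qubits and the dags $G_{R,w}$. It
does not address their space-time costs.

Several ingredients are borrowed. Thriftiness comes from \cite{CMWBS}. Arguments that read node values
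off later queries also appear for classical random oracles \cite{DNW,DKW}. Splitting time intervals
while descending a stack of well-connected layers is a classical pebbling argument \cite{LT}; see
\cite{RD} for expanders. Replacing qubits by the maximally mixed state is from \cite{Aar,KSW}.
Lemma \ref{l:guess} is a direct product bound of a known type \cite{KSW}, proved in the style of
\cite{DFMS}. Theorem \ref{t:exposed} rests on the bound of average sensitivity by query complexity
\cite{Shi}. Sections \ref{s:search} and \ref{s:sim} use the hybrid argument of \cite{BBBV}.
Theorem \ref{t:upper} is Gidney's measurement-based uncomputation \cite{Gid,KSS}.

\section{Results}

\subsection{Lower bound for reaching the root of an unexposed instance}\label{s:root}

\begin{theorem}\label{t:root}
For every small algorithm, every $z\in W^m$, every $i\in[m]$ and every $t\in[T]$,
\begin{equation}\label{e:overlap}
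\E_\omega\sum_{|c|=t}\sqrt{Q_i(c)}\;\norm{\Pi_i\psi_c}\le\beta ,
\end{equation}
and consequently
\begin{equation}\label{e:unexposed}
\E_\omega\sum_{|c|=t,\ i\notin X(c)}\norm{\Pi_i\psi_c}^2\le2\beta .
\end{equation}
\end{theorem}

\begin{proof}
If $i\notin X(c)$ then $\norm{\Pi_i\psi_c}\le\sqrt{P(c)}\le2\sqrt{Q_i(c)}$. So (\ref{e:unexposed})
follows from (\ref{e:overlap}). To prove (\ref{e:overlap}), fix $z$, $i$, $t$ and all $\omega_j$ with
$j\ne i$. Then $Q=Q_i$ is a fixed distribution on transcripts. We write $\ell_u$ for $\ell_{i,u}$.

For $u\in V$ let $\Gamma_u$ project onto the address of the thrifty variable of $u$ in $I_i$, and let
$\Gamma_\bot=1-\sum_u\Gamma_u$. A {\bf path} is a word $h=h_1\cdots h_t$ over $V\cup\{\bot\}$. For
$|c|=t$, let $\psi_{c,h}$ be defined like $\psi_c$, but with $\Gamma_{h_\tau}$ inserted just before query
$\tau$ for each $\tau\le t$.\footnote{For $\tau=t$ this means that $\Gamma_{h_t}$ is applied last.} For
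a function $F$ on paths put
\[
\psi_c[F]=\sum_hF(h)\,\psi_{c,h}.
\]
This is linear in $F$, and $\Pi_i\psi_c=\psi_c[F_0]$, where $F_0$ is the indicator of $h_t=\rt$.

A {\bf test} is the indicator of a set of paths of the form $S_1\times\cdots\times S_t$. A product of
tests is a test. For a test $F$, the vector $\psi_c[F]$ is obtained by inserting the projector
$\sum_{u\in S_\tau}\Gamma_u$ at each time $\tau$. Thus $\sum_c\norm{\psi_c[F]}^2$ is the probability
that all these projective measurements succeed, if we choose to make them.

A {\bf bottleneck test of size $r$} is a test together with an interval $\Delta\subseteq[t]$ and a set
$M$ of $r$ non-root nodes, such that:
\begin{enumerate}
\item $S_\tau\cap M=\emptyset$ for all $\tau\in\Delta$;
\item for each $v\in M$ there are a parent $u(v)$ of $v$ and a time $\tau_v\in\Delta$ with
      $S_{\tau_v}\subseteq\{u(v)\}$;
\item either $r=R$, or $r<R$ and $\Delta$ begins at time 1.
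\end{enumerate}
We need two lemmas about them. The first is purely combinatorial and does not involve the input.

\begin{lemma}\label{l:bottleneck}
$F_0$ is a sum of terms $\pm F$, where each $F$ is a bottleneck test, and for each $r\ge1$ at most
$(4T)^{11r}$ of the terms have size $r$.
\end{lemma}

\begin{lemma}\label{l:deduce}
If $F$ is a bottleneck test of size $r$, then
$\E_{\omega_i}\sum_{|c|=t}\sqrt{Q(c)}\,\norm{\psi_c[F]}\le(21T)^r\,2^{-wr/4}$.
\end{lemma}

Given these, the triangle inequality bounds the left side of (\ref{e:overlap}) by
$\sum_{r\ge1}\gamma^r$, where
\[
\gamma=(4T)^{11}\cdot21T\cdot2^{-w/4}\le2^{27}\,T^{12}\,2^{-w/4}\le2^{27-0.13w}.
\]
For large $w$ that sum is at most $2\gamma\le\beta$. It remains to prove the lemmas.

\begin{proof}[Proof of Lemma \ref{l:bottleneck}]
We describe a decision tree that examines a path $h$ with $h_t=\rt$. Its questions have the form
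``does $v$ occur in $h$ during the interval $\Delta$?''. At stage $j=0,1,\ldots$ it holds an interval
$\Delta$ and a set $A$ of $r=\min(2^j,R)$ nodes of layer $j$, all of which occur during $\Delta$. It
begins with $A=\{\rt\}$ and $\Delta=[t]$. All choices below are made by some fixed rule.

Choose a set $B$ of $3r$ children of nodes of $A$. Split $\Delta$ into two intervals of lengths
$\lceil|\Delta|/2\rceil$ and $\lfloor|\Delta|/2\rfloor$. For each $v\in B$ and each half, ask whether $v$
occurs in that half. This takes $6r$ questions. There are three cases.
\begin{itemize}
\item At least $r$ nodes of $B$ occur in neither half. Stop, and let $M$ consist of $r$ of them.
\item More than $2r$ nodes of $B$ occur in $\Delta$, and $r<R$. Let the new $A$ consist of $2r$ of them,
      and keep $\Delta$.
\item More than $2r$ nodes of $B$ occur in $\Delta$, and $r=R$. Some half contains occurrences of $R$ of
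      them. Let that half be the new $\Delta$, and those nodes the new $A$.
\end{itemize}
A stage with $r=R$ has $|\Delta|\ge R\ge2$, since the nodes of $A$ occur at different times. So there
are at most $\lceil\log T\rceil$ such stages, after $\log R$ stages with $r<R$. In particular the tree
stops before it runs out of layers. If it stops with $r<R$, then $\Delta=[t]$ and it has asked fewer
than $12r$ questions. If it stops with $r=R$, it has asked at most $6R(1+\lceil\log T\rceil)$. In both
cases the number is at most $n_r=6r\log(4T)$.

The function $F_0$ is the sum, over the leaves of this tree, of $F_0$ times the indicators of the answers
leading to the leaf. Fix a leaf, with its $r,A,\Delta,M$. Choose a parent $u(v)\in A$ of each $v\in M$.
On every path that reaches the leaf, $u(v)$ occurs during $\Delta$. So the term of this leaf is unchanged
if we multiply it by
\[
\prod_{u\in\{u(v):v\in M\}}\ \sum_{\tau\in\Delta}
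\mathbf 1[\text{the first occurrence of $u$ during $\Delta$ is at time $\tau$}].
\]
This product is a sum of at most $T^r$ tests. The indicator of an answer ``no'' is a test, and the
indicator of an answer ``yes'' is $1$ minus a test. Multiply everything out. A leaf with $y$ answers
``yes'' gives at most $2^yT^r$ signed tests. Each of them keeps the answers ``no'' about $M$, and fixes
an occurrence of each $u(v)$. So each is a bottleneck test of size $r$.

To count them, answer the questions at random, saying ``yes'' with probability $2/3$. A leaf at depth at
most $n_r$ is reached with probability at least $2^y3^{-n_r}$. Hence the sum of $2^y$ over these leaves
is at most $3^{n_r}\le(4T)^{10r}$. The number of terms of size $r$ is therefore at most
$(4T)^{10r}T^r$.
\end{proof}

For Lemma \ref{l:deduce} we need to know that being allowed to check guesses does not help much. An
{\bf equality query} to values $(\ell_v)_{v\in M}$ maps $\ket{v,y,b}$ to
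$\ket{v,y,b\oplus\mathbf 1[y=\ell_v]}$, where $v\in M$, $y\in W$ and $b$ is a bit.

\begin{lemma}\label{l:guess}
Let $|M|=r$, and let the $\ell_v$ for $v\in M$ be independent and uniform in $W$. A quantum algorithm with
unlimited space that makes $q$ equality queries outputs all of them with probability at most
$(2q+1)^{2r}2^{-wr}$.
\end{lemma}

\begin{proof}
We may take the algorithm to be unitary. An equality query equals $\prod_{v\in M}(1-2\Lambda_v)$, where
the $\Lambda_v$ are the mutually orthogonal projectors onto $\ket{v,\ell_v}\ket{-}$. Let $\xi$ be the
final state projected onto the correct output. For each $v$, expand the $q$ factors $1-2\Lambda_v$
according to the first query $j_v$ at which the summand $-2\Lambda_v$ is taken, with $j_v=\infty$ if
there is none. This gives
\[
\xi=\sum_{j\in([q]\cup\{\infty\})^M}(-2)^{|\{v\,:\,j_v<\infty\}|}\,\xi_j .
\]
Here $\xi_j$ is defined like $\xi$, except that the factor for $v$ is omitted before query $j_v$ and is
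replaced by $\Lambda_v$ at query $j_v$. If two finite $j_v$ are equal then $\xi_j=0$.

Otherwise consider the following algorithm, which makes no queries. In place of query $j_v$ it measures
the query register, the last qubit in the basis $\ket{\pm}$. If the result is $(v,y,-)$ it takes $y$ as
its guess for $\ell_v$, and if not it gives up. From then on it uses the guess to apply the factor for
$v$. When $j_v=\infty$ it takes its guess for $\ell_v$ from the final output. All its guesses are right
with probability at least $\norm{\xi_j}^2$. They are independent of the $\ell_v$, so
$\E\norm{\xi_j}^2\le2^{-wr}$. Minkowski's inequality now gives
$(\E\norm{\xi}^2)^{1/2}\le(2q+1)^r2^{-wr/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:deduce}]
Let $\Delta=[t_0,t_1]$. Suppose we start the algorithm just before query $t_0$, with a transcript and a
state whose joint distribution does not depend on $\omega_i$, and make the measurements of $F$ at times
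$t_0,\ldots,t$. We claim that, on average over $\omega_i$, they all succeed with probability at most
\[
\pi_r=(21T)^{2r}2^{-wr}.
\]

To see this, consider a player who is told everything about the input except the values $\ell_v$ for
$v\in M$, and who may make equality queries to those values. (He is told $J_i$ and the other $\ell_u$,
which are independent of them.) He simulates the algorithm during $\Delta$. At time $\tau$ he computes,
coherently, the node $u$ whose thrifty variable in $I_i$ is being addressed, or $\bot$ if there is none.
This means comparing at most five arguments with the values of the children, so five equality queries
suffice. He measures whether the result lies in $S_\tau$, and gives up if it does not.

If $\tau=\tau_v$, the address register now holds one definite string, the name of the thrifty variable
of $u(v)$. That name contains $\ell_v$, which he reads without disturbing the state.

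Next he answers the query. If it is to the thrifty variable of $u$ in $I_i$, then $u\notin M$ by
condition 1, so he knows the answer $\ell_u$. In every other case the answer comes from $J_i$ or from
another instance. Finally he erases his scratch work with five more equality queries. If all the
measurements during $\Delta$ succeed, he has found every $\ell_v$ with $v\in M$, using at most $10T$
equality queries. The claim follows from Lemma \ref{l:guess}.

If $r<R$ then $t_0=1$, and the claim applies to the true initial state. By Cauchy--Schwarz and Jensen,
\[
\E_{\omega_i}\sum_c\sqrt{Q(c)}\,\norm{\psi_c[F]}
\le\Bigl(\E_{\omega_i}\sum_c\norm{\psi_c[F]}^2\Bigr)^{1/2}\le\sqrt{\pi_r},
\]
which is enough.

Now let $r=R$. For a transcript $e$ of length $t_0$, let $\phi_e$ be $\psi_e$ with the projectors of $F$
inserted at times $1,\ldots,t_0-1$. Then $\sum_e\norm{\phi_e}^2\le1$. If $c$ has length $t$ and extends
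$e$, written $c\sqsupseteq e$, then $\psi_c[F]=D_c\phi_e$, where $D_c$ is the product of the remaining
operators and projectors. Let $\pi(e)$ be the probability that the measurements at times
$t_0,\ldots,t$ succeed when the algorithm starts from $e$ and the maximally mixed state. Then
\[
\sum_{c\sqsupseteq e}\norm{D_c\phi_e}^2
\le\norm{\phi_e}^2\sum_{c\sqsupseteq e}\operatorname{Tr}(D_c^\dagger D_c)
=\norm{\phi_e}^2\,2^s\,\pi(e).
\]
Also $\sum_{c\sqsupseteq e}Q(c)=Q(e)$. Applying Cauchy--Schwarz first over $c$ and then over $e$ gives
\[
\sum_c\sqrt{Q(c)}\,\norm{\psi_c[F]}
\le\sum_e\norm{\phi_e}\sqrt{2^s\,Q(e)\,\pi(e)}
\le\Bigl(2^s\sum_eQ(e)\,\pi(e)\Bigr)^{1/2}.
\]
The weights $Q(e)$ sum to 1 and do not depend on $\omega_i$; this is why the length of the transcript
costs nothing. By the claim, $\E_{\omega_i}\pi(e)\le\pi_R$ for each $e$. So by Jensen the expectation is
at most $2^{s/2}\sqrt{\pi_R}\le(21T)^R2^{-wR/4}$, as $s\le Rw/2$.
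\end{proof}

This completes the proof of Theorem \ref{t:root}.
\end{proof}

\subsection{Upper bound on the number of exposed instances}\label{s:exposed}

\begin{theorem}\label{t:exposed}
For every hybrid algorithm with $T$ queries and every $z$, we have
$\E_\omega\sum_{|c|=T+1}P(c)\,|X(c)|\le8T$.
\end{theorem}

\begin{proof}
Let $\Psi=\bigoplus_{|c|=T+1}\psi_c$, a unit vector depending on $\omega$. Split $O$ according to the
instance addressed. Each summand depends on at most one $\omega_i$, so $\Psi$ is a sum of functions that
each depend on at most $T$ of the $\omega_i$. Hence its orthogonal (Efron--Stein) decomposition
\cite[Section 8.3]{OD} has the form $\Psi=\sum_{|U|\le T}\Psi_U$, with $U\subseteq[m]$. Let $\Psi^i$ be
the vector obtained by replacing $\omega_i$ with an independent copy $\omega_i'$. Then
\begin{equation}\label{e:influence}
\sum_i\E\norm{\Psi-\Psi^i}^2=2\sum_i\E\norm{\Psi-\E_{\omega_i}\Psi}^2
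=2\sum_U|U|\;\E\norm{\Psi_U}^2\le2T .
\end{equation}

Fix $\omega$ and $i$. Let $\mathcal E$ be the set of full transcripts that expose $i$, and let
$p=P(\mathcal E)$. Grouping these transcripts by their shortest prefix $e$ with $P(e)>4Q_i(e)$ shows that
$Q_i(\mathcal E)\le p/4$. The part of $\Psi$ indexed by $\mathcal E$ has norm $\sqrt p$. The same part of
$\Psi^i$ has mean squared norm $Q_i(\mathcal E)$ over $\omega_i'$. By the triangle inequality,
\[
\bigl(\E_{\omega_i'}\norm{\Psi-\Psi^i}^2\bigr)^{1/2}\ge\sqrt p-\sqrt{p/4},
\]
so $p\le4\,\E_{\omega_i'}\norm{\Psi-\Psi^i}^2$. Sum over $i$, average over $\omega$, and use
(\ref{e:influence}).
\end{proof}

\subsection{Lower bound for search}\label{s:search}
We use the following fact here and in Section \ref{s:sim}.

\begin{fact}\label{f:distance}
Let $P(c)=\norm{\psi_c}^2$ and $P'(c)=\norm{\psi'_c}^2$ be distributions on full transcripts. If
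$\sum_{c\in\mathcal G}\norm{\psi_c-\psi'_c}^2\le\varepsilon^2$, then the statistical distance between $P$
and $P'$ is at most $P(c\notin\mathcal G)+2\varepsilon$.
\end{fact}

Indeed, for any event $\mathcal A$, the square roots of $P(\mathcal A\cap\mathcal G)$ and
$P'(\mathcal A\cap\mathcal G)$ lie in $[0,1]$ and differ by at most $\varepsilon$. Hence
$P(\mathcal A)-P'(\mathcal A)\le P(c\notin\mathcal G)+2\varepsilon$.

Let $\OR$ be the total function on $W^m$ that asks whether some $z_i$ equals $1$. Then $\OR\circ\DE$ is
total as well.

\begin{theorem}\label{t:search}
Every hybrid algorithm with at most $Rw/2$ qubits that solves $\OR\circ\DE$ makes at least $m/25$
queries.
\end{theorem}

\begin{proof}
Suppose $T<m/25$. Then the algorithm is small. Let $O,\psi_c,P,X$ refer to the input given by
$z=(0,\ldots,0)$ and $\omega$. For $j\in[m]$, let $O',\psi'_c$ refer to the input with the same $\omega$
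and with $z_j$ changed to $1$. Put
\[
\varepsilon_t=\Bigl(\sum_{|c|=t,\ j\notin X(c)}\norm{\psi_c-\psi'_c}^2\Bigr)^{1/2},
\]
so that $\varepsilon_1=0$. We have $O\psi_c-O'\psi'_c=O'(\psi_c-\psi'_c)+(O-O')\psi_c$, and the last term
has norm at most $2\norm{\Pi_j\psi_c}$. The operators $K_{co}$ preserve total squared norm, and $X$ grows
along a transcript. Therefore
\[
\varepsilon_{t+1}\le\varepsilon_t+2\Bigl(\sum_{|c|=t,\ j\notin X(c)}\norm{\Pi_j\psi_c}^2\Bigr)^{1/2}.
\]
By (\ref{e:unexposed}) and Jensen, $\E_\omega\,\varepsilon_{T+1}\le2T\sqrt{2\beta}$.

The two inputs have different answers, so their transcript distributions are at distance at least $1/3$.
By Fact \ref{f:distance}, $1/3\le P(j\in X(c))+2\varepsilon_{T+1}$. Average over $\omega$ and $j$, and
apply Theorem \ref{t:exposed}:
\[
\frac13\le\frac{8T}m+4T\sqrt{2\beta}\le\frac8{25}+4\sqrt2\cdot2^{w/100-w/16}.
\]
This is false for large $w$.
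\end{proof}

\subsection{Lower bound for arbitrary outer problems}\label{s:sim}

\begin{theorem}\label{t:sim}
Let $2^{-w/25}\le\delta\le1$. For every small algorithm with $T$ queries, there is a classical randomized
algorithm that makes at most $3456\,T^4/\delta^3$ queries to $z\in W^m$ and has the following property.
For every $z$, its output is within statistical distance $\delta$ of the output of the small algorithm
on the input given by $z$ and a random $\omega$.
\end{theorem}

\begin{proof}
Put $L=24T/\delta$ and $\theta=\delta^3/(3456\,T^3)$, so that $4T\sqrt{L\theta}=\delta/3$. For
$Y\subseteq[m]$, let $O_Y$ be the query operator of the input in which $z_i$ is replaced by $0$ for all
$i\notin Y$.

The classical algorithm samples $\omega$ itself. It keeps a transcript $c$, a description of a vector
$\tilde\psi_c$, and the set $Y(c)$ of positions of $z$ it has queried. It begins by drawing $o$ with
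probability $\norm{K_o\ket0}^2$ and setting $\tilde\psi_o=K_o\ket0$. Before simulating a query, it adds
to $Y(c)$ every $i$ with
\[
\norm{\Pi_i\tilde\psi_c}^2>\theta\norm{\tilde\psi_c}^2
\]
and queries those $z_i$. There are at most $1/\theta$ such $i$, because the $\Pi_i$ are mutually
orthogonal. It can now compute $\tilde\psi_{co}=K_{co}O_{Y(c)}\tilde\psi_c$ for each $o$, and it draws
the next outcome with probability $\norm{\tilde\psi_{co}}^2/\norm{\tilde\psi_c}^2$. At the end it
produces the output belonging to its transcript. It makes at most $T/\theta$ queries. For fixed $z$ and
$\omega$, it reaches $c$ with probability $\norm{\tilde\psi_c}^2$.

Fix $z$ and $\omega$. The sets $X(c)$ below are those of the true run; the classical algorithm does not
need to know them. Let $\mathcal G_t$ be the set of transcripts of length $t$ with $|X(c)|\le L$, and put
\[
\varepsilon_t^2=\sum_{c\in\mathcal G_t}\norm{\psi_c-\tilde\psi_c}^2,\qquad
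\eta_t^2=\sum_{|c|=t}\ \sum_{i\notin X(c)}\norm{\Pi_i\psi_c}^2 .
\]
Then $\varepsilon_1=0$. For $c\in\mathcal G_t$ we compare both runs with the intermediate operator
$O'=O_{X(c)\cup Y(c)}$:
\[
O\psi_c-O_{Y(c)}\tilde\psi_c
=O'(\psi_c-\tilde\psi_c)+(O-O')\psi_c+(O'-O_{Y(c)})\tilde\psi_c .
\]
The second term has squared norm at most $4\sum_{i\notin X(c)}\norm{\Pi_i\psi_c}^2$. The third has
squared norm at most
\[
4\sum_{i\in X(c)\setminus Y(c)}\norm{\Pi_i\tilde\psi_c}^2\le4L\theta\norm{\tilde\psi_c}^2 .
\]
Every transcript in $\mathcal G_{t+1}$ extends one in $\mathcal G_t$, so
$\varepsilon_{t+1}\le\varepsilon_t+2\eta_t+2\sqrt{L\theta}$.

By (\ref{e:unexposed}) and Jensen, $\E_\omega\eta_t\le\sqrt{2m\beta}$. By Theorem \ref{t:exposed} and
Markov's inequality, $\E_\omega P(c\notin\mathcal G_{T+1})\le8T/L=\delta/3$. So Fact \ref{f:distance}
bounds the statistical distance by
\[
\frac\delta3+4T\sqrt{2m\beta}+4T\sqrt{L\theta}\le\frac{2\delta}3+4\sqrt2\cdot2^{-0.0475w}.
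\]
For large $w$ this is at most $\delta$.
\end{proof}

\subsection{Upper bound, and the separations}\label{s:sep}

\begin{theorem}\label{t:upper}
Given a hybrid algorithm for $\Phi$ with $s_0$ qubits and $T_0$ queries, there is one for $\Phi\circ\DE$
with $s_0+O(Rw)$ qubits and $O(Rw^2T_0)$ queries. Its output has the same distribution as that of the
given algorithm on the list of root values.
\end{theorem}

\begin{proof}
We implement the map $\ket{i,b}\mapsto\ket{i,b\oplus z_i}$ exactly, where $z_i$ is the root value of
$I_i$. Let $L_j(i)$ be the string of values of the nodes in layer $j$ of $I_i$. It has at most $Nw$ bits.
Given $i$, and also $L_{j+1}(i)$ if $j<w$, we can XOR $L_j(i)$ into a register with at most $N$ queries.

To \emph{release} a register holding $L_j(i)$, measure it in the Hadamard basis and reset it. The outcome
$y$ is uniform, and the only effect on the remaining state is the phase $(-1)^{y\cdot L_j(i)}$. Keep in
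classical memory the XOR $d_j$ of the outcomes obtained for layer $j$.

Make passes $j=0,1,\ldots,w$. Pass $j$ computes $L_w(i),L_{w-1}(i),\ldots,L_j(i)$ in turn. It releases
each layer once the next is computed, except that it keeps layer $j+1$. Then it does the following.
\begin{enumerate}
\item If $j=0$, it XORs $L_0(i)=z_i$ into $b$.
\item It applies the phase $(-1)^{d_j\cdot L_j(i)}$ and sets $d_j$ to zero.
\item It erases $L_j(i)$ by computing it again, and then releases layer $j+1$ if $j<w$.
\end{enumerate}
Pass $j$ and the later passes release only layers numbered above $j$. So after the last pass all the
phases are gone. At most two layers are held at once, which takes $2Nw+O(w)$ extra qubits, and there are
$O(Nw^2)$ queries.
\end{proof}

\begin{cor}\label{c:main}
Let $w$ be large and $w\le S\le2^{w/100}$. There are two decision problems, each with $2^{\Theta(w)}$
variables of $w$ bits, with the following properties. All implied constants are absolute.
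\begin{itemize}
\item[(a)] The first is solved by a hybrid algorithm with $O(S)$ qubits and $O(Sw^2)$ queries. Every
hybrid algorithm with $S$ qubits that solves it makes $\Omega(2^{w/800})$ queries.
\item[(b)] The second is a total function. With $m=\lfloor2^{w/100}\rfloor$, it is solved by a hybrid
algorithm with $O(S)$ qubits and $O(\sqrt m\,Sw)$ queries, and classically with $O(mS)$ queries. Every
hybrid algorithm with $S$ qubits that solves it makes at least $m/25$ queries.
\end{itemize}
\end{cor}

\begin{proof}
Let $R$ be the least power of 2 with $R\ge2S/w$. Then $R\ge2$ and $S\le Rw/2\le2S$, and
(\ref{e:standing}) holds for $R$. The root of $G$ has at least three children, no node has more than
five, and $G$ has $O(Rw)$ nodes. So for $m\le2^{w/100}$ the number of variables lies between $2^{3w}$ and
$2^{6w}$.

For (a), let $k=\lfloor w/100\rfloor$ and $m=2^k$. View $z$ as a function from $\{0,1\}^k$ to $W$, and let
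$\Phi$ be Simon's problem: decide whether $z$ is injective, or is two-to-one and invariant under some
nonzero XOR shift. We use the following result \cite{Simon}.
\begin{quote}
\emph{Simon's problem is solved with $O(k)$ quantum queries, $O(w)$ qubits and classical
postprocessing. Classical randomized algorithms need $\Omega(2^{k/2})$ queries to solve it with any
constant error below $1/2$.}
\end{quote}
Theorem \ref{t:upper} gives the upper bound for $\Phi\circ\DE$. An algorithm with $S$ qubits either makes
more than $2^{w/100}$ queries or is small. If it is small, Theorem \ref{t:sim} with $\delta=1/12$ gives a
classical algorithm for $\Phi$ with error $5/12$ and $O(T^4)$ queries. Hence $T=\Omega(2^{k/8})$.

For (b), take $\OR\circ\DE$. Apply Theorem \ref{t:upper} to Grover's algorithm \cite{Grover}, which uses
$O(\sqrt m)$ queries and $O(w)$ qubits. A classical algorithm can evaluate every node of every instance.
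The lower bound is Theorem \ref{t:search}.
\end{proof}

A superpolynomial gap does not require any promise on the oracle, if we allow search problems.

\begin{cor}
There is a polynomial $w(\lambda)$ such that for every polynomial $S(\lambda)$ there is a search problem,
relative to a uniformly random oracle with $O(w)$-bit addresses and answers, with these properties.
Solutions can be checked with polynomially many classical queries. Polynomially many qubits and queries
suffice to find one with probability $1-o(1)$. Every hybrid algorithm with $S$ qubits and polynomially
many queries finds one with only negligible probability.
\end{cor}

\begin{proof}
Yamakawa and Zhandry \cite{YZ} prove the following.
\begin{quote}
\emph{There is a search problem $\Phi$, relative to a uniformly random function with addresses and
answers of length polynomial in $\lambda$, whose solutions can be checked classically in polynomial time
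and found by a polynomial-time quantum algorithm with probability $1-o(1)$. Every classical algorithm
with polynomially many queries finds a solution with negligible probability.}
\end{quote}
Choose $w$ to be at least $\lambda$, at least the answer length, and at least 100 times the address
length. Let $z\in W^m$ be the table of the function, padded with random bits. Let $R\ge2$ be the least
power of 2 with $Rw/2\ge S$, and consider $\Phi\circ\DE$. Its uniformly random input is the input given
by uniform $z$ and $\omega$. To check a solution, evaluate the roots that the checker for $\Phi$ asks
for. To find one, use Theorem \ref{t:upper}. An algorithm with $S$ qubits and polynomially many queries
is small for large $\lambda$. If it succeeded with probability $1/p(\lambda)$ infinitely often, for a
polynomial $p$, then Theorem \ref{t:sim} with $\delta=1/(2p(\lambda))$ would contradict the classical
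hardness of $\Phi$.
\end{proof}

\section{Open problem}
Theorem \ref{t:search} is linear in the classical query complexity of $\OR$, whereas Theorem \ref{t:sim}
loses a fourth power. The problem we leave is to decide whether every small algorithm can be simulated,
to within constant error, with $O(T)$ classical queries to $z$. By Theorem \ref{t:exposed} the set of
root values that matter has that size on average. The difficulty is for the simulation to find this set
without already knowing $z$. Our hard problems are all built by composition, and the method as it stands
gives nothing for collision finding or element distinctness.

\end{document}
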